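\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\pl}{\partial}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\ta}{\theta}
\newcommand{\oa}{\omega}
\newcommand{\vea}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\fm}{\mathfrak m}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}

\begin{document}
\title[Vacuum boundary of large damped Euler flows]{Global Existence and Sharp Asymptotics of the Vacuum Boundary for Damped Compressible Euler Equations with Large Spherically Symmetric Data in M-D}
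\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
T.-P. Liu asked whether a finite mass of gas governed by the damped compressible Euler equations approaches the Barenblatt solution, together with its vacuum boundary. Convergence of the boundary has been known only for small smooth perturbations of that solution. We settle the question for all bounded, compactly supported, spherically symmetric data, in every dimension $n\ge2$ and for every adiabatic exponent $\ga>1$. Shocks, interior vacuum and focusing at the origin are allowed. We construct a global entropy solution in $\R^n$, and prove that the support of every such solution has radius
$$R(t)=R_*t^{\ka}\Big(1+\ka(1-\ka)\frac{\ln t}{t}+O\Big(\frac1t\Big)\Big),\qquad \ka=\frac1{n(\ga-1)+2},$$
where $R_*t^\ka$ is the Barenblatt radius. The remainder is optimal. The main new tool is a comparison principle for the particle paths of entropy solutions.
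\end{abstract}

\section{Introduction}
We study the Cauchy problem for an isentropic gas with friction in $\R^n$, $n\ge2$:
\begin{subequations}\label{euler}\begin{align}
&\pl_t\rho+{\rm div}(\rho\mathbf u)=0,\\
&\pl_t(\rho\mathbf u)+{\rm div}(\rho\mathbf u\otimes\mathbf u)+\nabla p=-\rho\mathbf u,\\
&(\rho,\mathbf u)|_{t=0}=(\rho_0(r),\,u_0(r)x/r),\qquad r=|x|.
\end{align}\end{subequations}
The unknowns are the density $\rho$ and the velocity $\mathbf u$. The pressure is $p=\rho^\ga$ with $\ga>1$, and $c=\sqrt{p'(\rho)}$ is the sound speed. Our only assumption on the data is that
\begin{equation}\label{data}
\rho_0\ge0,\quad \rho_0,u_0\in L^\infty,\quad {\rm supp}\,\rho_0\text{ is compact},\quad M=\int_0^\infty\rho_0r^{n-1}dr>0.
\end{equation}
The following constants are used throughout:
$$\alpha=n(\ga-1),\qquad \ka=\frac1{\alpha+2},\qquad \beta=\frac{\ga-1}2,\qquad N=\frac{\ga}{\ga-1}.$$

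If inertia is neglected, the momentum equation becomes Darcy's law $\nabla p=-\rho\mathbf u$, and the density obeys the porous media equation $\pl_t\rho=\Delta\rho^\ga$. The Barenblatt solution \cite{Ba} of this equation is $t^{-n\ka}\bar\rho_0(t^{-\ka}r)$, with velocity $\ka x/t$, where
\begin{equation}\label{profile}
\bar\rho_0(y)=\Big(\frac{\ka}{2N}(R_*^2-y^2)\Big)_+^{1/(\ga-1)},\qquad \int_0^{R_*}\bar\rho_0\,y^{n-1}dy=M.
\end{equation}
Its boundary $r=R_*t^\ka$ is a physical vacuum: $c^2$ vanishes there with nonzero slope. Liu \cite{Liu} found exact solutions of \eqref{euler} with the same profile. They can be written as
\begin{equation}\label{liu}
\tilde\rho=\ta^{-n}\bar\rho_0(r/\ta),\qquad \tilde{\mathbf u}=\frac{\ta'}{\ta}x,\qquad \ta''+\ta'=\ka\ta^{-\alpha-1}.
\end{equation}
We fix one of them by $\ta(0)=1$, $\ta'(0)=\ka$. Liu showed that these solutions are asymptotic to the Barenblatt solution, and raised the question of whether the same is true for general data.

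Two lines of work address this question. The first treats small smooth perturbations of the Barenblatt solution. Global existence was proved by Luo and Zeng \cite{LZ} in 1D, and by Zeng \cite{Z17} for spherically symmetric flows in 3D. In these two settings, Zeng \cite{Z20} showed that the vacuum boundary converges to the Barenblatt boundary (shifted, in 1D), with an error smaller than any negative power of $\ln t$. Without symmetry, the almost global result of \cite{Z21} was recently made global in 2D and 3D by Zeng \cite{Z25}. There the boundary is located up to an error of order $t^\ka$ times the size of the perturbation.

The second line treats large bounded entropy solutions in 1D. Huang, Marcati and Pan \cite{HMP} and Huang, Pan and Wang \cite{HPW} proved that the density converges in $L^p$ and in $L^1$; see \cite{LX} for later rates. As \cite{Z20,Z25} point out, these arguments give no information on the vacuum boundary, and they are hard to carry over to several dimensions. The first obstacle is genuine. An integral estimate does not see a thin layer of gas running far ahead of the rest, yet that layer determines the boundary.

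In this paper we answer Liu's question for all data satisfying \eqref{data}. We prove that a global entropy solution exists, and that every such solution satisfies
$$R(t)=R_*\ta(t)+O(t^{\ka-1}),$$
where $R(t)$ is the radius of the support. In particular $R(t)-R_*t^\ka\to0$. The error has the size of a time translation of \eqref{liu}, so it cannot be improved. The same estimate holds for all particle paths outside an arbitrarily small inner core. We also obtain the optimal $L^1$ rate for the density, and Darcy's law. To our knowledge, this is the first determination of the vacuum boundary for large data, and the rate is new even for the small spherically symmetric solutions of \cite{Z17,Z20}. We do not treat nonsymmetric data or the time-dependent damping of \cite{Z25}.

We now describe the proof. Let $X(t,m)$ be the radius of the sphere that encloses the mass $m$. For the porous media equation, $X$ obeys a comparison principle, the shifting comparison of V\'azquez \cite{Va}. We show that a version of it survives inertia and shocks. The linear model is the factorization
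$$(\pl_t+\pl_m+\tfrac12)(\pl_t-\pl_m+\tfrac12)\zeta=\tfrac14\zeta$$
of the telegraph equation, which yields a maximum principle of the type introduced in \cite{ANP}. Two difficulties arise in the nonlinear problem. The entropy inequalities propagate only \emph{upper} bounds for the Riemann invariants $c/\beta\pm u$, and the unknown solution is not close to the barrier. Convexity resolves both. Let $\zeta\ge0$ be the distance from $X$ to a slowly varying barrier. We prove that one Riemann invariant exceeds its value on the barrier by at most about $\zeta/2$; the main nonlinear error in this step has a favorable sign. Since $c$ is a convex function of the specific volume, this bound turns into a linear transport inequality which keeps $\zeta$ positive.

The comparison principle is applied in the outer part of the gas, with barriers that have a boundary layer of width $t^{\ka-1}$. It needs information on an interior shell, which comes from an energy estimate. Our Lyapunov functional is of the kind used by Carrillo, Choi and Tse \cite{CCT}, and at first it gives only the relative rate $t^{-\ka}$ known from Otto's theory \cite{Ot}. This suffices for a first comparison, which shows that the relative displacement tends to zero uniformly. A nonlinear Hardy inequality with the best constant then improves the interior rate to $t^{-1}$, and a second comparison carries this rate to the boundary.

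Existence also requires an argument, because spherical waves can focus. Without damping, smooth solutions may become unbounded at the origin \cite{MRRS}. Bounded solutions are known outside a ball or for outgoing data \cite{Ts06,HLY}. The finite energy solutions of \cite{LW,CP,Sc} include the origin, but come with no pointwise bound near the vacuum boundary. We obtain such a bound, uniformly in time, from an invariant region that depends on the enclosed mass and on a primitive of the energy density. The idea of letting an invariant region depend on integrals of the solution is taken from Tsuge \cite{Ts23}.

Section \ref{sec2} introduces the mass coordinate and states Theorems \ref{exist} and \ref{main}. Section \ref{sec3} proves existence. Section \ref{sec4} contains the energy estimates, the comparison principle and the construction of barriers. The Appendix records the tools from compensated compactness and the expansion of $\ta$.

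\section{Reformulation of the problem and main results}\label{sec2}
We write $\mathbf u=u(t,r)x/r$, with $u=0$ where $\rho=0$, and set
$$k=k(\rho)=c/\beta,\qquad w_\pm=k\pm u,\qquad V=k+|u|.$$
Let $\nu$ be the probability measure on $[-1,1]$ proportional to $(1-s^2)^{(3-\ga)/(2\ga-2)}ds$. The weak entropy pairs are \cite{LPT}
$$\eta_\psi=\rho\int\psi(u+ks)\,d\nu,\qquad q_\psi=\rho\int(u+cs)\psi(u+ks)\,d\nu .$$
The choice $\psi(\xi)=\xi^2/2$ gives the energy $\eta_*=\rho u^2/2+p/(\ga-1)$ and its flux $q_*=(\eta_*+p)u$. For a flow with cross-section $a(r)$ and friction coefficient $f$, put $g=a'/a$ and $\fm(t,r)=\int_0^ra\rho\,dr'$. The entropy inequalities are
\begin{equation}\label{ent}
\pl_t(a\eta_\psi)+\pl_r(aq_\psi)\le a\rho\int\big\{gcs(\psi-u\psi')-fu\psi'\big\}\,d\nu\qquad\text{for all convex }\psi,
\end{equation}
where $\psi$ and $\psi'$ are evaluated at $u+ks$. Problem \eqref{euler} corresponds to $a=r^{n-1}$ and $f=1$.

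\begin{defn}\label{def}
A pair $(\rho,u)$ with $\rho\ge0$ is a \emph{radial entropy solution} of \eqref{euler} if the following hold.
\begin{itemize}
\item[(i)] It solves \eqref{euler} in the sense of distributions on $[0,\infty)\times\R^n$. The energy $E(t)=\int\eta_*r^{n-1}dr$ is bounded, and $E'+\int\rho u^2r^{n-1}dr\le0$ in the sense of distributions.
\item[(ii)] For every $\mu>0$, $V$ is essentially bounded on $\{\fm>\mu\}$.
\item[(iii)] The inequalities \eqref{ent} hold in $\{t>0,\ \fm>0\}$.
\end{itemize}
\end{defn}

By (i), mass is conserved, $\fm$ is continuous, and $\fm_t+u\fm_r=0$. Condition (ii) is weaker than the uniform bound assumed in the 1D theory, and it allows blow-up at the origin. Define
$$X(t,m)=\min\{r:\fm(t,r)\ge m\},\quad 0<m\le M,\qquad R(t)=X(t,M).$$
Thus $R(t)$ is the radius of the support. If $|u|\le\Lambda$ on $\{\fm>\mu\}$, then $\max(\fm,\mu)$ is nondecreasing along lines of speed $\Lambda$ and nonincreasing along lines of speed $-\Lambda$. Hence $X(\cdot,m)$ is $\Lambda$-Lipschitz for $m>\mu$, and $R(t)<\infty$. Moreover $X$ is increasing and left continuous in $m$, and the change of variables $dm=\rho r^{n-1}dr$ gives
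\begin{equation}\label{lag}
X_t=u(t,X),\qquad \pl_m\frac{X^n}n=\frac1{\rho(t,X)}+\text{a nonnegative singular measure}.
\end{equation}
The singular part accounts for interior vacuum. Let $\bar m(y)=\int_0^y\bar\rho_0s^{n-1}ds$, and let $y(m)\in[0,R_*]$ be its inverse. The particle paths of \eqref{liu} are $\ta(t)y(m)$, and we define the perturbation $\oa$ by
$$X(t,m)=\ta(t)\big(y(m)+\oa(t,m)\big).$$

\begin{thm}\label{exist}
Let $n\ge2$ and $\ga>1$. For all data satisfying \eqref{data}, problem \eqref{euler} has a radial entropy solution. It satisfies $V\le C\fm^{-j}$ a.e., where $j=N(n+1/\beta)/(2n)$ and $C$ is independent of $t$.
\end{thm}

\begin{thm}\label{main}
Let $n\ge2$ and $\ga>1$, and let $(\rho,u)$ be any radial entropy solution with data satisfying \eqref{data}. Then, as $t\to\infty$,
\begin{equation}\label{radius}
R(t)=R_*\ta(t)+O(t^{\ka-1})=R_*t^\ka\Big(1+\ka(1-\ka)\frac{\ln t}t+O\Big(\frac1t\Big)\Big).
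\end{equation}
More precisely, for each $m_0\in(0,M)$ there are constants $C$ and $T$ such that, for $t\ge T$,
\begin{subequations}\begin{align}
&|X(t,m)-\ta(t)y(m)|\le Ct^{\ka-1}&&\text{for }m_0\le m\le M,\label{paths}\\
&k(\rho)+|u|\le k(\tilde\rho)+Ct^{\ka-1}&&\text{a.e. in }\{\fm\ge m_0\},\label{point}\\
&\|\rho-\tilde\rho\|_{L^1(\R^n)}\le\frac Ct,\qquad\int_{\R^n}\rho\Big|\mathbf u-\frac{\ka x}t\Big|^2dx\le Ct^{2\ka-3}&&\text{for a.e. }t.\label{L1}
\end{align}\end{subequations}
\end{thm}

\begin{rmk}
Time translates of \eqref{liu} are radial entropy solutions, and $\ta(t+1)-\ta(t)\sim\ka t^{\ka-1}$. So the rates in \eqref{radius}, \eqref{paths} and the $L^1$ estimate are optimal. The logarithmic term in \eqref{radius} is the same for all data of mass $M$. Theorem \ref{main} does not rely on uniqueness, which we do not claim.
\end{rmk}

\begin{rmk}
No condition is imposed on how $\rho_0$ vanishes. Nevertheless, by \eqref{paths}, if $t^{\ka-1}\ll d\ll t^\ka$, then the mass within distance $d$ of the boundary is $1+o(1)$ times the corresponding mass for $\tilde\rho$. In this averaged sense, the flow always develops a physical vacuum.
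\end{rmk}

\section{Proof of Theorem \ref{exist}}\label{sec3}
\subsection{Preliminaries}
We write $F\les G$ if $F\le CG$, and $F\approx G$ if $F\les G\les F$. For a smooth flow,
$$\pl_tw_\pm+(u\pm c)\pl_rw_\pm=\mp fu-guc.$$
The next lemma is the corresponding maximum principle for entropy solutions. It is used in the proofs of both theorems.

\begin{lem}\label{max}
Let $(\rho,u)$ satisfy \eqref{ent} in $O=\{t_0<t<t_1,\ \fm>\mu\}$. Assume that $\rho,u,f,g$ are bounded in $O$ and that $\rho$ has bounded support. Let $A$, $A_r$, $A_0$ be bounded on bounded subsets of $O$, with $A_t\ge A_0$ in the sense of distributions. Fix a sign, put $w=w_\pm$, and assume:
\begin{itemize}
\item[(a)] $\rho(w-A)_+=0$ in $O\cap\{\fm<\mu'\}$ for some $\mu'>\mu$, and $\int_{\fm>\mu}\rho(w-A)_+dr\to0$ essentially as $t\downarrow t_0$;
\item[(b)] $A_0+(u\pm c)A_r\pm fu+guc\ge-C(w-A)$ a.e. in $\{\rho>0,\ w>A\}$.
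\end{itemize}
Then $w\le A$ a.e. in $O\cap\{\rho>0\}$.
\end{lem}

\begin{proof}
We treat the sign $+$; for the other sign, replace $\psi(\xi)$ by $\psi(-\xi)$ and $s$ by $-s$. Put $\xi=u+ks$. Suppose first that $A$ is smooth, and let $\varphi\ge0$ be a test function. Test \eqref{ent} for $\psi=(\cdot-v)_+$ with $6(v-A)_+\varphi$, and integrate over $v\in\R$. Since $6\int(v-A)_+(\xi-v)_+dv=(\xi-A)_+^3$, we obtain
\begin{align*}
&\pl_t\Big(a\rho\int(\xi-A)_+^3d\nu\Big)+\pl_r\Big(a\rho\int(u+cs)(\xi-A)_+^3d\nu\Big)\\
&\qquad\le a\rho\int\Big\{gcs(\xi-A)_+^3-3(\xi-A)_+^2\big[A_0+(u+cs)A_r+fu+gucs\big]\Big\}d\nu .
\end{align*}
The general case follows by mollifying $A$ and $A_0$.

Let $d=w-A$, so that $\xi-A=d-k(1-s)$. Where $\xi>A$ we have $c(1-s)\le\beta d$, so the square bracket is at least $-Cd$ by (b). The measure $\nu$ is doubling at $s=1$. Therefore, for $d>0$,
$$d\int(\xi-A)_+^2d\nu\le d^3\nu\{k(1-s)<d\}\les d^3\nu\{k(1-s)<d/2\}\les\int(\xi-A)_+^3d\nu .$$
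By (a), we may integrate in $r$ without boundary terms. Gronwall's inequality shows that $\rho\int(\xi-A)_+^3d\nu=0$.
\end{proof}

We approximate the problem on the whole line, extending $\rho_0$ evenly and $u_0$ oddly. Let $\langle r\rangle=(r^2+\vea^2)^{1/2}$. Let $0\le\chi\le1$ be a Lipschitz function with $\chi=0$ on $[0,1/2]$ and $\chi=1$ on $[1,\infty)$. Set
\begin{equation}\label{approx}
a=\langle r\rangle^{n-1},\qquad f=1+\frac{(n-1)c}{\langle r\rangle}\chi(\vea V).
\end{equation}
The added friction makes the set $\{V\le1/\vea\}$ invariant. As shown in the Appendix, for small $\vea$ there is a global solution of \eqref{ent} with these coefficients and data. It has $\rho$ even, $u$ odd and $V\le1/\vea$, and its support is bounded on bounded time intervals. We omit the index $\vea$. In this section, constants do not depend on $\vea$.

The energy inequality reads
\begin{equation}\label{en}
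\pl_t(a\eta_*)+\pl_r(aq_*)+fa\rho u^2=-\mathfrak d\le0 .
\end{equation}
Hence $\int a\eta_*dr$, $\iint fa\rho u^2\,drdt$ and the total mass of $\mathfrak d$ are bounded by a constant $E_1$. By H\"older's inequality, $\fm\les\langle r\rangle^{n/N}$ for $r>0$.

\subsection{Uniform estimates}
\begin{lem}\label{sup}
We have $V\les\fm^{-j}$ a.e. in $\{t>0,\ r>0\}$.
\end{lem}

\begin{proof}
Let $\mathcal E_+=-\int_r^\infty a\eta_*$ and $\mathcal E_-=-\int_0^ra\eta_*$. By \eqref{en} and symmetry,
$$\pl_r\mathcal E_\pm=\pm a\eta_*,\qquad\pl_t\mathcal E_\pm\ge\mp aq_* .$$
For a large constant $L$, put $A=L\fm^{-j}\exp(\mathcal E_\pm+E_1)$. Then $A\ge L\fm^{-j}$ and $A_t\ge A_0:=A(\mp aq_*+ja\rho u/\fm)$. We compute
$$A_0+(u\pm c)A_r=Aa\rho c\Big(\frac{u^2}2+\frac{c^2}{\ga(\ga-1)}\mp\frac{uc}\ga\mp\frac j\fm\Big).$$
The quadratic form in $(u,c)$ is positive definite. Where $w_\pm>A$ we have $\fm V^2\gtrsim L^2$, because $j\ge1/2$ and $\fm\les1$. So at such points
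\begin{equation}\label{gain}
A_0+(u\pm c)A_r\gtrsim Aa\rho cV^2\ge A^2a\rho cV.
\end{equation}

To verify (b) in Lemma \ref{max}, we may assume that $\pm fu+guc<0$. Let $d=\min(\langle r\rangle,1)$, so that $d\gtrsim\fm^{N/n}$. If $\pm u\le0$, then $k>A\ge1$. If $\pm u>0$, then $gc>f\ge1$. In both cases $c\gtrsim d$. Consequently $|fu|+|guc|\les cV/d$. On the other hand, by the choice of $j$, the right side of \eqref{gain} is bounded below by a constant multiple of
$$A^2d^{\,n+1/\beta}\,cV/d\gtrsim L^2cV/d.$$
Thus (b) holds for large $L$.

For (a), note that $A\ge1/\vea$ where $\fm$ is small. Also $A\ge V_0:=\sup V|_{t=0}$ for large $L$. Taking $\psi=(|\xi|-V_0)_+$ in \eqref{ent} gives $\int\eta_\psi dr\to0$ as $t\downarrow0$, and hence $\int\rho(V-V_0)_+dr\to0$. Lemma \ref{max} now yields $w_\pm\le A\les\fm^{-j}$.
\end{proof}

In particular, the supports are bounded uniformly in $\vea$ on bounded time intervals.

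\begin{lem}\label{conc}
For $T,r_0>0$,
$$\int_0^T\!\!\int_{r_0}^\infty a\rho V^3\le C(T,r_0),\qquad \int_0^T\!\!\int_0^{r_0}a\eta_*\le C(T)(r_0+\sqrt\vea),$$
and
\begin{equation}\label{fric}
\int_0^T\!\!\int(f-1)a\rho|u||r|\le C(T)\sqrt\vea .
\end{equation}
\end{lem}

\begin{proof}
As in \cite{LPT}, we use $\psi=\xi|\xi|=\xi_+^2-\xi_-^2$. The defect measures in \eqref{ent} for $\xi_+^2$ and $\xi_-^2$ are nonnegative, and their sum is $2\mathfrak d$. So for this $\psi$, \eqref{ent} is an equality up to a measure of total variation at most $2E_1$.

The quantity $u\int\psi\,d\nu$ is positive for $u\ne0$, and $c\int s\psi\,d\nu$ is positive for $c>0$. By homogeneity, $q_\psi\gtrsim\rho V^3$. The right side of \eqref{ent} is $O(a\rho V^2+a\rho V^3/|r|)$. Testing with $r_+^l$, $l\ge2$, gives
$$l\int_0^T\!\!\int_0^\infty r^{l-1}a\rho V^3\le C(T,l)+C_1\int_0^T\!\!\int_0^\infty r^{l-1}a\rho V^3,$$
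where $C_1$ is independent of $l$. The first estimate follows on taking $l>C_1$.

On the supports we have $(f-1)r^2\le C(T)\vea V^2$. Together with \eqref{en} and the Cauchy--Schwarz inequality, this gives \eqref{fric}. Finally, test the momentum equation
\begin{equation}\label{mom}
\pl_t(a\rho u)+\pl_r(a\rho u^2+ap)=gap-fa\rho u
\end{equation}
with $\phi={\rm sign}(r)\min(|r|,r_0)$. Since $g\phi\ge0$, the second estimate follows from \eqref{fric}.
\end{proof}

\subsection{Passage to the limit}
The functions $\fm$ are uniformly H\"older continuous in $r$, and $\fm_t$ is bounded in $L^\infty_tL^1_r$. So a subsequence converges locally uniformly to a function $\fm_*$. On compact subsets of the open set $\{\fm_*>0\}$, Lemma \ref{sup} bounds $V$ uniformly, and $f=1$ for small $\vea$. There, by \eqref{ent}, $\pl_t\eta_\psi+\pl_rq_\psi$ is a bounded sequence of measures for each smooth $\psi$. By (C2) in the Appendix, a further subsequence of $(\rho,\rho u)$ converges a.e. in $\{\fm_*>0\}$. On $\{\fm_*=0\}$ we have $a\rho\to0$ in $L^1_{\rm loc}$.

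By Lemma \ref{conc} and H\"older's inequality, $a\rho$, $a\rho u$, $a\rho u^2$ and $ap$ therefore converge in $L^1((0,T)\times(0,\infty))$ for every $T$. The limit has mass function $\fm_*$, and it satisfies the energy inequality, the bound $V\les\fm_*^{-j}$, and \eqref{ent} in $\{\fm_*>0\}$.

It remains to check the equations across the origin. By spherical averaging, a test vector field on $\R^n$ reduces to an odd Lipschitz function $\phi$ of $r$. For such $\phi$ the product $g\phi$ is uniformly bounded, so we can pass to the limit in \eqref{mom}. The added friction disappears by \eqref{fric}. The mass equation passes to the limit directly. This proves Theorem \ref{exist}. \qed

\section{Proof of Theorem \ref{main}}\label{sec4}
From now on $(\rho,u)$ is a fixed radial entropy solution, and constants may depend on it. We put $h=\ta^{1/\ka}$. By the Appendix, $h'>0$ and
\begin{equation}\label{h}
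h=t+(1-\ka)\ln t+O(1),\qquad h'=1+O(1/t).
\end{equation}

\subsection{Energy estimates}
Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the inner product and norm of $L^2((0,M),dm)$. In this subsection we also regard $\oa$ as a function of $y$. Its derivative has an absolutely continuous part $\oa_y$ and a nonnegative singular part $\oa^s$. Set
$$\xi=(\oa_y,\oa/y,\dots,\oa/y)\in\R^n,\qquad J=\prod_i(1+\xi_i),\qquad dS=y^{n-1}d\oa^s.$$
Then $\rho=\ta^{-n}\bar\rho_0/J$ by \eqref{lag}, and $d(y^{n-1}\oa)=\sum_i\xi_i\,y^{n-1}dy+dS$. On $(-1,\infty)^n$, define
$$e(\xi)=\frac{J^{1-\ga}-1}{\ga-1}+\sum_i\xi_i,\qquad \Phi(\xi)=\xi\cdot\nabla e(\xi)=\sum_i\xi_i\Big(1-\frac{J^{1-\ga}}{1+\xi_i}\Big).$$
The function $e$ is convex and vanishes to second order at $0$. Hence $\Phi\ge e\ge0$. We introduce
\begin{align*}
\cF&=\frac\ka2\|\oa\|^2+\int_0^{R_*}\bar\rho_0^\ga\,\big(e\,y^{n-1}dy+dS\big),&
\cD&=\ka\|\oa\|^2+\int_0^{R_*}\bar\rho_0^\ga\,\big(\Phi\,y^{n-1}dy+dS\big).
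\end{align*}
Clearly $\cD\ge\cF\ge0$ and $\cD\ge\ka\|\oa\|^2$.

\begin{lem}\label{ident}
Let $\mathcal I=\|\oa\|^2/2$ and $\ell=1+2\ta'/\ta$. In the sense of distributions,
\begin{equation}\label{two}
\mathcal I''+\ell\,\mathcal I'+\frac\cD h=\|\oa_t\|^2,\qquad \frac12\big(\|\oa_t\|^2\big)'+\ell\|\oa_t\|^2+\frac{\cF'}h\le0 .
\end{equation}
Moreover, for a.e. $t$ and all $m$,
\begin{equation}\label{CK}
|\bar m(y+\oa)-m|\les\|\rho-\tilde\rho\|_{L^1(\R^n)}\les\cF^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Put
$$\mathcal U=\frac1{\ga-1}\int\bar\rho_0^{\ga-1}J^{1-\ga}dm,\qquad\mathcal P=\int\bar\rho_0^{\ga-1}J^{1-\ga}\sum_i\frac1{1+\xi_i}\,dm .$$
Since $(\bar\rho_0^\ga)'=-\ka y\bar\rho_0$, we have $\ka\langle y,\oa\rangle=\int\bar\rho_0^\ga\,d(y^{n-1}\oa)$. It follows that
\begin{equation}\label{FD}
\cF=\frac\ka2\big(\|y+\oa\|^2-\|y\|^2\big)+\mathcal U-\mathcal U|_{\oa=0},\qquad \cD=\ka\langle y+\oa,\oa\rangle+\mathcal P-\alpha\,\mathcal U .
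\end{equation}
We use three relations:
\begin{align*}
&\tfrac12(\|u\|^2)'+\|u\|^2\le-(\ta^{-\alpha}\mathcal U)',\\
&\langle u,X\rangle'-\|u\|^2+\langle u,X\rangle=\alpha\ta^{-\alpha}\mathcal U,\\
&\langle u,y\rangle'+\langle u,y\rangle=\ta^{-\alpha-1}\mathcal P .
\end{align*}
The first is the energy inequality. The second is the momentum equation tested with $x$. For the third, test the radial momentum equation with $\phi(\fm)$, where $\phi$ is smooth and vanishes near $0$. As $\fm_t+u\fm_r=0$, this gives
$$\langle u,\phi\rangle'+\langle u,\phi\rangle=\int\Big(pX^{n-1}\phi'+(n-1)\frac{p\,\phi}{\rho X}\Big)dm .$$
Now let $0\le\phi'\uparrow y'(m)$ and use monotone convergence.

The three left sides are the pairings of $X_{tt}+X_t$ with $X_t$, $X$ and $y$, written in weak form. By \eqref{liu},
$$X_{tt}+X_t=\ta(\oa_{tt}+\ell\oa_t)+\ka\ta^{-\alpha-1}(y+\oa).$$
We combine the relations according to $\oa=X/\ta-y$ and $\oa_t=X_t/\ta-\ta'X/\ta^2$. This only involves multiplication by smooth functions of $t$, and the inequality receives a positive factor. With \eqref{FD}, the result is \eqref{two}.

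Let $\hat\rho(y)=\ta^n\rho(t,\ta y)$. By \eqref{FD}, \eqref{profile} and conservation of mass,
\begin{align*}
\cF&=\int_0^\infty\Big\{\frac{\hat\rho^\ga-\bar\rho_0^\ga}{\ga-1}+\frac\ka2(y^2-R_*^2)(\hat\rho-\bar\rho_0)\Big\}y^{n-1}dy\\
&\ge\frac1{\ga-1}\int_0^{R_*}\big\{\hat\rho^\ga-\bar\rho_0^\ga-\ga\bar\rho_0^{\ga-1}(\hat\rho-\bar\rho_0)\big\}y^{n-1}dy
\gtrsim\int_0^{R_*}\bar\rho_0^{\ga-2}(\bar\rho_0-\hat\rho)_+^2\,y^{n-1}dy .
\end{align*}
The two densities have equal mass, and $\bar\rho_0^{2-\ga}$ is integrable on $(0,R_*)$. So the Cauchy--Schwarz inequality gives the second bound in \eqref{CK}. The first follows by comparing the two mass functions at $r=X(t,m)$.
\end{proof}

\begin{lem}\label{decay}
Suppose that $\cD\ge(\sigma-Ct^{-\delta})\|\oa\|^2$ for a.e. large $t$, where $0<\sigma\le1$ and $0<\delta\le1/2$. Then $\cF+t\|\oa_t\|^2\les t^{-2\sigma}$ for a.e. large $t$.
\end{lem}

\begin{proof}
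Let $\mathcal H=\|\oa_t\|^2/2+\cF/h$. By \eqref{two}, $\mathcal H'\le-\|\oa_t\|^2$. Put
$$\mathcal L=\mathcal I+\mathcal I'+2\mathcal H=\tfrac12\|\oa+\oa_t\|^2+\tfrac12\|\oa_t\|^2+2\cF/h\approx\mathcal I+\mathcal H.$$
Since $\ell-1=O(1/t)$, \eqref{two} gives
\begin{equation}\label{lyap}
\mathcal L'+\tfrac34\|\oa_t\|^2+\cD/h\le Ct^{-2}\mathcal I .
\end{equation}
For large $t$, Young's inequality and $\cF\le\cD$ yield
$$\frac{2\sigma}t(\mathcal L-\mathcal I)\le\frac34\|\oa_t\|^2+\frac{C}{t^2}\mathcal I+\frac Ct\frac\cD h.$$
By the hypothesis and \eqref{h},
$$\Big(1-\frac Ct\Big)\frac\cD h\ge\Big(\frac{2\sigma}t-\frac{C'}{t^{1+\delta}}\Big)\mathcal I .$$
Hence $\mathcal L'+2\sigma t^{-1}\mathcal L\le Ct^{-1-\delta}\mathcal L$, and so $\mathcal L\les t^{-2\sigma}$. Integrating \eqref{lyap} over $(t/2,t)$ gives $\int_{t/2}^t\mathcal H\les t^{-2\sigma}$. As $\mathcal H$ is nonincreasing, $\mathcal H\les t^{-1-2\sigma}$.
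\end{proof}

The hypothesis always holds with $\sigma=\ka$. The following nonlinear Hardy inequality will allow us to take $\sigma=1$. It requires no smallness of $\oa_y$.

\begin{lem}\label{hardy}
If $\vea$ is small and $\|\oa\|_{L^\infty}\le\vea^2$, then $\cD\ge(1-C\vea)\|\oa\|^2$.
\end{lem}

\begin{proof}
Let $\bar\xi=n^{-1}\sum_i\xi_i$. Let $G$ be the convex function equal to $s^2$ for $|s|\le\vea$, and to $2\vea|s|-\vea^2$ otherwise. The quadratic part of $\Phi$ at $0$ is
$$|\xi|^2+(\ga-1)n^2\bar\xi^2\ge n(1+\alpha)\bar\xi^2 .$$
By convexity of $e$, the ratio $\Phi/|\xi|$ is nondecreasing along rays. We use Taylor's formula for $|\xi|\le4n(1+\alpha)\vea$, and this monotonicity for larger $|\xi|$. This gives, for all $\xi$,
\begin{equation}\label{Phi}
\Phi\ge(1-C\vea)\,n(1+\alpha)G(\bar\xi),\qquad \Phi\ge\tfrac12|\xi|\min(|\xi|,\vea).
\end{equation}

Now $\oa/y=y^{-n}\big(\int_0^y\bar\xi\,ns^{n-1}ds+S((0,y))\big)$. Jensen's inequality and $|G'|\le2\vea$ imply
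$$(1-C\vea)(1+\alpha)\,y^nG(\oa/y)\le\int_0^y\big(\Phi\,s^{n-1}ds+dS\big).$$
Multiply by $-(\bar\rho_0^\ga)'=\ka y\bar\rho_0$ and integrate. Since $\ka(1+\alpha)=1-\ka$, we find
$$(1-C\vea)(1-\ka)\int_{|\oa|\le\vea y}\oa^2dm\le\cD-\ka\|\oa\|^2 .$$
Where $|\oa|>\vea y$ we have $y<\vea$. There \eqref{Phi} gives $\Phi\ge|\oa|/2$, so $\oa^2\le2\vea^2\Phi$. The integral of $\oa^2$ over this set is therefore $O(\vea^2\cD)$, and the lemma follows.
\end{proof}

\subsection{The comparison principle}
Fix $0<m_1<m_2<m_3<M$, and let $\Lambda\ge1$ bound $V$ on $\{\fm>m_1\}$. Let $\Xi(m)$ be the multiple of $(m_2-m)_+^6$ with $\Xi(m_1)=\Lambda+2$.

A \emph{barrier} is a positive continuous function $Y(t,m)$ on $[T,\infty)\times[m_1,M]$ which is smooth, with $Y_m>0$, for $m<M$. We write $F_Y=F_m/Y_m$, and associate with $Y$ the quantities
$$\varrho=\frac1{Y^{n-1}Y_m},\qquad K=k(\varrho),\qquad U=Y_t,\qquad \cR=U_t+U+Y^{n-1}\pl_m\varrho^\ga .$$
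Thus $\cR$ is the residual in the momentum equation. Fix a sign, $+$ for an outer barrier and $-$ for an inner one, and put
$$W=K\pm U,\qquad 2B=\mp(1+\beta)W_Y-(n-1)\beta\,\frac{U\mp K}Y .$$
From $K_t=-\beta K(U_Y+(n-1)U/Y)$ and $Y^{n-1}\pl_m\varrho^\ga=\beta KK_Y$, we obtain
\begin{equation}\label{W}
W_t\pm\beta KW_Y\pm U+(n-1)\beta UK/Y=\pm\cR .
\end{equation}

\begin{prop}\label{comp}
There is $\vea_0=\vea_0(n,\ga,\Lambda)>0$ with the following property. Let $Y$ be a barrier, let $\zeta=\pm(Y-X)$, and assume:
\begin{itemize}
\item[(H1)] $\pm\cR\ge0$, $\ K+|U|\le1$, $\ K|\Xi_Y|\le\vea_0(\Xi+|\cR|)$, and
$$Y^{-1}+|K_t|/K+|K_Y|+|U_Y|+|B_t|+K|B_Y|+|\Xi_Y|\le\vea_0;$$
\item[(H2)] for the sign $+$, $KY^{n-1}\varrho\le C(M-m)$ on bounded time intervals;
\item[(H3)] $\zeta\ge4\Lambda+5$ for $T\le t\le T+1$, and $\zeta$ has a positive lower bound on $[T,T']\times[m_1,m_3]$ for each $T'$.
\end{itemize}
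Then $\zeta>0$ on $[T,\infty)\times[m_1,M]$, and for a.e. $(t,m)$,
\begin{equation}\label{wb}
w_\pm(t,X)\le W+\zeta+\Xi .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. If $\inf\zeta>0$ on $[T,t_1]\times[m_1,M]$, then \eqref{wb} holds for $t<t_1$.}

Replace $Y(t,m)$ and $\Xi(m)$ by $Y(t,m-\delta)$ and $\Xi(m-\delta)$, on $[m_1+\delta,M]$. This preserves (H1). For small $\delta$ it also preserves $\zeta>0$ up to time $t_1$, and $\zeta\ge4\Lambda+4$ for $t\le T+1$. We will let $\delta\to0$ at the end, so we may assume that $Y$ is smooth up to $m=M$.

Evaluate all barrier quantities at $m=\fm(t,r)$, and extend $\zeta$ as $(\pm(Y-r))_+$. This agrees with the previous definition at a.e. point where $\rho>0$. Define
$$A=W+H,\qquad H=\frac\zeta2+B\frac{K\zeta}{K+\zeta}+\Xi .$$
Since $|B|\les\vea_0$, we have $\zeta/4+\Xi\le H\le\zeta+\Xi$. We apply Lemma \ref{max} with $A_0=A_t$. Condition (a) holds, because $A\ge\Lambda$ in the gas for $t\le T+1$ and near the inner edge of the barrier.

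Consider a point with $\rho>0$ and $w_\pm>A$. There $H\le\Lambda+1$, so $\zeta\les1$. Let $D=\pl_t+(u\pm c)\pl_r$. For a function $F(t,m)$,
$$DF=F_t\pm\Gamma F_Y,\qquad\Gamma=\Big(\frac rY\Big)^{n-1}\frac{\rho c}\varrho .$$
The chain rule expresses $DA\pm u+(n-1)uc/r$ as a Lipschitz function of $u$, for fixed $t,r,m,\rho$. Changing $u$ so that $k\pm u=A$ therefore costs $O(w_\pm-A)$. Thus (b) follows if we prove
\begin{equation}\label{goal}
DA\pm u+(n-1)uc/r\ge0\qquad\text{when }\ \pm(u-U)=H-d,\quad d:=k-K .
\end{equation}

Write
$$\frac{\rho c}\varrho=\beta K\Big(\frac kK\Big)^{1+1/\beta}=\beta K+(1+\beta)d+Q .$$
By strict convexity, $Q\gtrsim d^2/(K+|d|)$. Hence
$$|d|+\Gamma\les K+Q,\qquad d^2\les Q,\qquad \frac{\zeta}{K+\zeta}(K+Q)\le\zeta+Q .$$
Let $\cO$ denote any term bounded by $C(n,\ga,\Lambda)\,\vea_0(H+Q+|\cR|)$. Since $|r-Y|=\zeta$, we have $\Gamma=\beta K+(1+\beta)d+Q+\cO$. Therefore
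\begin{equation}\label{Dz}
D\zeta=\pm(U-u)+\Gamma-c=2d+Q-H+\cO .
\end{equation}
Also $uc=\beta\{UK+(U\mp K)d\pm Hk\mp d^2\}$. So \eqref{W} and the definition of $B$ give
\begin{equation}\label{DW}
DW\pm u+(n-1)uc/r=\pm\cR+H-(1+2B)d+\cO .
\end{equation}
Finally,
$$DH=\Big(\frac12+\frac{BK^2}{(K+\zeta)^2}\Big)D\zeta+\frac{K\zeta}{K+\zeta}DB+\frac{B\zeta^2}{(K+\zeta)^2}DK+D\Xi .$$
By (H1), $|DK|+K|DB|\les\vea_0(K+Q)$ and $|D\Xi|\les(K+Q)|\Xi_Y|$. So the last three terms are $\cO$. The same is true of $Bd\,\{1-K^2/(K+\zeta)^2\}$. By \eqref{Dz},
$$DH=(1+2B)d+\tfrac12(Q-H)+\cO .$$
When we add this to \eqref{DW}, the terms linear in $d$ cancel:
$$DA\pm u+(n-1)uc/r=|\cR|+\tfrac12(H+Q)+\cO .$$
This is nonnegative for small $\vea_0$. We have proved \eqref{goal}, and with it \eqref{wb}.

\emph{Step 2. Positivity of $\zeta$.}

The function $\inf_m\zeta(t,m)$ is continuous in $t$. Suppose that it first vanishes at $t_1>T+1$. Let $\Psi=\pm(Y^n-X^n)/n$, so that $\Psi\approx\zeta$ for $t\le t_1$. For $t<t_1$ and $m>m_2$, Step 1 gives $\pm(U-u)\ge k-K-\zeta$. Hence
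$$\Psi_t\ge Y^{n-1}(k-K)-C\Psi .$$
Since $k$ is a convex function of $1/\rho$, \eqref{lag} implies, in the sense of measures,
$$k-K\ge-\beta K\varrho\Big(\frac1\rho-\frac1\varrho\Big)\ge\pm\beta K\varrho\,\Psi_m .$$
With $c_0=\beta KY^{n-1}\varrho$, we arrive at
$$\Psi_t\mp c_0\Psi_m\ge-C\Psi\qquad\text{in }(T,t_1)\times(m_2,M).$$
So $e^{Ct}\Psi$ is nondecreasing along a.e. integral curve of $\dot m=\mp c_0$.

Follow such a curve backward in time. For the sign $+$, it moves toward $m=M$ but cannot reach it, by (H2); so it enters $\{t<T+1\}$. For the sign $-$, it enters $\{t<T+1\}$ or $\{m<m_3\}$. By (H3), $\Psi$ is therefore bounded below a.e. by a positive constant. The bound holds everywhere up to $t_1$, because $X$ is continuous in $t$ and left continuous in $m$. This contradicts the choice of $t_1$.
\end{proof}

\subsection{Construction of the barriers}
The solution \eqref{liu} cannot serve as a barrier, since its $K_Y$ is unbounded at the vacuum boundary. We modify it in a thin layer. Fix $\iota\in(1/N,1)$ and define
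$$\pi_-(Z)=Z+(1+Z)^{1-\iota}.$$
Let $\pi_+$ be a smooth function on $(0,\infty)$ such that
$$0<\pi_+'<1,\qquad \pi_+=Z^{2\ga/(\ga+1)}\ \text{ for small }Z,\qquad \pi_+'=1-Z^{-\iota}\ \text{ for large }Z .$$
For $\pi=\pi_\pm$ we then have $\pm(1-\pi')\approx(1+Z)^{-\iota}$.

Fix $b\neq1$ with $0<b<\min(2,N\iota)$. Given large constants $L$ and $t_0$, put
$$s=t\pm t_0,\qquad \tau=s+(1-\ka)\ln s\pm\frac{s^{1-b}}{1-b},\qquad \mu=\Big(\frac L\tau\Big)^N,$$
$$z=M-m,\qquad Z=z/\mu,\qquad \tilde z=\mu\pi(Z),\qquad \tilde y=y(M-\tilde z).$$
The barrier is
\begin{equation}\label{Y}
Y=\tau^\ka\hat Y,\qquad \hat Y^n=y(m_1)^n+n\int_{m_1}^m\frac{dm'}{\bar\rho_0(\tilde y)} .
\end{equation}
Its density is $\varrho=\tau^{-n\ka}\bar\rho_0(\tilde y)$.

\begin{lem}\label{bar}
There are $L$ and $s_*$, independent of $t_0$, such that \eqref{Y} is a barrier satisfying {\rm(H1)} and {\rm(H2)} for $s\ge s_*$. Moreover, for $i=0,1,2$,
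\begin{equation}\label{close}
|(\tau\pl_t)^i(\hat Y-y)|+|\tilde y-y|\les\mu^{1/N}(1+Z)^{1/N-\iota}\le L/\tau .
\end{equation}
\end{lem}

\begin{proof}
Implicit constants in this proof are independent of $L$ and $t_0$, and $s_*$ is chosen after $L$. Put $v(z)=1/\bar\rho_0(y(M-z))$. By \eqref{profile}, the functions
$$z^{-1/N}\big(R_*-y(M-z)\big)\qquad\text{and}\qquad z^{1/\ga}v(z)$$
are smooth positive functions of $z^{1/N}$ for $0\le z<M$.

\emph{Step 1. Proof of \eqref{close}.} For $Z\ge1$, we have $(\mu\pl_\mu)^i(\tilde z-z)=O(zZ^{-\iota})$. For $Z\le1$, we have $\tilde z\les\mu$. This gives the bound on $\tilde y-y$, and also
$$\big|(\mu\pl_\mu)^i\big(v(\tilde z)-v(z)\big)\big|\les\mu^{-1/\ga}\begin{cases}Z^{-1/\ga-\iota},&Z\ge1,\\ Z^{-2/(\ga+1)},&Z\le1.\end{cases}$$
The right side is integrable in $Z$, since $1/\ga+\iota>1$. Now use $\hat Y^n-y^n=n\int_z^{M-m_1}(v(\tilde z)-v(z))\,dz$ to obtain \eqref{close}. The integrability also shows that $Y$ is continuous up to $m=M$.

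\emph{Step 2. The residual.} Since $b<2$,
$$(\tau^\ka)''+(\tau^\ka)'=\ka\tau^{\ka-1}\Big(\tau'+\tau''-(1-\ka)\frac{\tau'^2}\tau\Big)=\ka\tau^{\ka-1}\big(1\pm s^{-b}+o(s^{-b})\big).$$
Also $Y^{n-1}\pl_m\varrho^\ga=-\ka\tau^{\ka-1}\hat Y^{n-1}\tilde y^{2-n}\pi'(Z)$. By \eqref{close},
$$\frac{\pm\cR}{\ka\tau^{\ka-1}}\ge c_1s^{-b}+(1+Z)^{-\iota}\big(c_1-C(\mu+z)^{1/N}\big)$$
for some $c_1>0$. The last term is nonnegative when $z$ is below a fixed small number. Otherwise it is $O(\mu^\iota)=O((L/\tau)^{N\iota})$, which is $o(s^{-b})$. Hence
\begin{equation}\label{res}
\pm\cR\gtrsim\tau^{\ka-1-b}.
\end{equation}

\emph{Step 3. The remaining conditions.} Let $\mathsf S=z\pl_z$ for the sign $+$, and $\mathsf S=(z+\mu)\pl_z$ for the sign $-$. All derivatives of $\ln\tilde z$ of orders one and two with respect to $\mathsf S$ and $\tau\pl_t$ are bounded. So the same is true of $\ln\varrho$ and $\ln K$. By \eqref{Y} and \eqref{close}, it is also true of $\ln Y$. We have $Y\approx\tau^\ka$, $K\approx\tau^{\ka-1/2}\tilde z^{1/(2N)}$, and
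$$KY^{n-1}\varrho\approx\tau^{-1/2}\tilde z^{1-1/(2N)}=L^{-1/2}\mu\,\pi(Z)^{1-1/(2N)} .$$
The exponent in $\pi_+$ was chosen so that $\pi_+^{1-1/(2N)}\les Z$, which proves (H2). Also $\pi_-^{1-1/(2N)}\les1+Z$. Thus in both cases
$$K\pl_Y=\mathsf d\,\mathsf S,\qquad |\mathsf d|+|\mathsf S\mathsf d|+|\tau\pl_t\mathsf d|\les L^{-1/2}.$$
Consider the quantities
$$K_Y=\mathsf d\,\mathsf S\ln K,\qquad U_Y=-\pl_t\ln(Y^{n-1}\varrho),\qquad U/Y=\pl_t\ln Y,\qquad K/Y .$$
For $\tau\ge L$, they are $O(L^{-1/2})$, together with their first derivatives with respect to $\mathsf S$ and $\tau\pl_t$. Hence $|K_Y|+|U_Y|+|B_t|+K|B_Y|\les L^{-1/2}$, and we fix $L$ to make this sum at most $\vea_0/2$.

The quantities $K$, $U$, $1/Y$, $K_t/K$ and $\Xi_Y$ tend to zero as $s\to\infty$. Finally, by Young's inequality and \eqref{res},
$$K|\Xi_Y|\le C\tau^{-1/2}\Xi^{5/6}\le\vea_0\Xi+C(\vea_0)\tau^{-3}\le\vea_0(\Xi+|\cR|)$$
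for large $s$. This proves (H1).
\end{proof}

We can now transfer a rate from the interior to the boundary.

\begin{prop}\label{outer}
Suppose that $\cF\les t^{-2\sigma}$ for a.e. large $t$, where $\sigma=\ka$ or $\sigma=1$. Then, for large $t$,
$$\sup_{m_1\le m\le M}|\oa|\les\begin{cases}t^{-\ka/2}&\text{if }\sigma=\ka,\\ t^{-1}&\text{if }\sigma=1.\end{cases}$$
If $\sigma=1$, then \eqref{point} also holds with $m_0=m_3$.
\end{prop}

\begin{proof}
Take $b=\ka/2$ if $\sigma=\ka$, and $1<b<\min(2,N\iota)$ if $\sigma=1$. By \eqref{CK} and continuity in $t$, there is $T_0$ such that
\begin{equation}\label{collar}
|\oa|\les t^{-\sigma}\qquad\text{for }t\ge T_0,\quad m_1\le m\le m_3 .
\end{equation}
Take $T=T_0$ for the outer barrier, and $T=2t_0$ for the inner one. In both cases $s\ge\max(t_0,t/2)$ for $t\ge T$. We check (H3) for large $t_0$.

On $[m_1,m_3]$, \eqref{close} gives $\hat Y-y=O(\tau^{-N\iota})$. So, with constants independent of $t_0$,
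$$(Y/y)^{1/\ka}=\tau+O(1),\qquad (X/y)^{1/\ka}=h+O(t^{1-\sigma}).$$
By \eqref{h},
$$\pm(\tau-h)\ge t_0+\frac{s^{1-b}}{1-b}-C .$$
For either choice of $\sigma$, the right side dominates both error terms for all $t\ge T$, provided that $t_0$ is large. This is the second part of (H3).

Now let $T\le t\le T+1$. For the outer barrier, $X\le R(t)$ is bounded independently of $t_0$, whereas $Y\gtrsim t_0^\ka$. For the inner barrier, \eqref{CK} gives $X\ge h^\ka(y-o(1))$ uniformly in $m$, whereas $Y=\tau^\ka(y+o(1))$ and $\tau/h\to1/2$ as $t_0\to\infty$. In both cases $\inf\zeta\to\infty$ as $t_0\to\infty$, which is the first part of (H3).

We fix $t_0$. By Proposition \ref{comp}, $X$ lies between the two barriers for all large $t$. By \eqref{h} and \eqref{close}, both barriers equal $\ta\,(y+O(t^{-\min(b,1)}))$. This proves the bound on $\oa$.

Let $\sigma=1$. Then $\zeta+|U|\les t^{\ka-1}$ and $\tau=h+O(1)$. We have
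$$K=\tau^{\ka-1/2}k(\bar\rho_0(\tilde y)),\qquad k(\tilde\rho(t,X))=h^{\ka-1/2}k(\bar\rho_0(y+\oa)).$$
The function $k(\bar\rho_0(\cdot))$ is H\"older continuous with exponent $1/2$, and $|\tilde y-y|+|\oa|\les1/t$. So these two expressions differ by $O(t^{\ka-1})$. Now \eqref{point} follows from \eqref{wb} for the two signs.
\end{proof}

\subsection{Completion of the proof}
Choose $m_3=m_0$. Lemma \ref{decay} with $\sigma=\ka$ gives $\cF\les t^{-2\ka}$. By Proposition \ref{outer}, $|\oa|\les t^{-\ka/2}$ on $[m_1,M]$. On $(0,m_1]$, \eqref{CK} gives $|\oa|\les t^{-\ka/n}$, because $y(m)$ is H\"older continuous with exponent $1/n$ away from $m=M$. Hence $\|\oa\|_{L^\infty}\les t^{-\ka/n}$, and Lemma \ref{hardy} yields
$$\cD\ge\big(1-Ct^{-\ka/(2n)}\big)\|\oa\|^2 .$$
We can therefore apply Lemma \ref{decay} with $\sigma=1$, and obtain
\begin{equation}\label{sharp}
\cF+t\|\oa_t\|^2\les t^{-2}.
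\end{equation}
A second application of Proposition \ref{outer} proves \eqref{paths} and \eqref{point}. Taking $m=M$ in \eqref{paths} and using \eqref{h} gives \eqref{radius}.

The $L^1$ estimate follows from \eqref{CK} and \eqref{sharp}. Finally,
$$u-\frac{\ka X}t=\ta\oa_t+\ka\Big(\frac{h'}h-\frac1t\Big)X ,\qquad \frac{h'}h-\frac1t=O\Big(\frac{\ln t}{t^2}\Big).$$
Together with \eqref{sharp}, this gives the second estimate in \eqref{L1}. Theorem \ref{main} is proved. \qed

\section*{Appendix}
{\bf Compensated compactness.}
We use two results, valid for every $\ga>1$. They are due to DiPerna \cite{Di}, Ding, Chen and Luo \cite{DCL}, Lions, Perthame and Tadmor \cite{LPT}, and Lions, Perthame and Souganidis \cite{LPS}. The second is combined here with Murat's lemma \cite{Mu}.
\begin{itemize}
\item[(C1)] For data with $V\le\Lambda$, the homogeneous 1D system ($a=1$, $f=0$) has a global solution with $V\le\Lambda$ that satisfies all the inequalities \eqref{ent}, including the initial data. It is a vanishing viscosity limit, so we may take $\rho$ even and $u$ odd if the data have this symmetry.
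\item[(C2)] Suppose that, on an open set, a sequence $(\rho,u)$ has $V$ uniformly bounded, and that $\pl_t\eta_\psi+\pl_rq_\psi$ is locally bounded in the space of measures for each smooth $\psi$. Then a subsequence of $(\rho,\rho u)$ converges a.e.
\end{itemize}

{\bf The approximate solutions.}
We solve \eqref{ent} with the coefficients \eqref{approx} by fractional steps, as in \cite{DCL}. Write $\mathsf U=(\rho,\rho u)$. On each time interval $((i-1)\delta,i\delta)$, solve the homogeneous system by (C1). At $t=i\delta$, apply for a time $\delta$ the flow of
$$\dot k=-guc,\qquad \dot u=-fu .$$
Along this flow, $\dot V\le-(f-|g|c)|u|$, which is nonpositive when $V\ge1/\vea$. So both steps preserve the bound $V\le1/\vea$. They also preserve the symmetry, and the support grows at most with speed $1/\vea$.

For convex $\psi$, the entropy $\eta_\psi$ is convex in $\mathsf U$ \cite{LPT}. So the entropy inequalities in each strip hold up to the weak trace at its final time. For smooth $\psi$, each jump changes $\eta_\psi$ by $O(\delta)$. By (C2), a subsequence of the resulting functions $\mathsf U^\delta$ converges a.e. to some $\mathsf U$.

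The source terms are evaluated on $\hat{\mathsf U}^\delta$, defined as $\mathsf U^\delta(i\delta-)$ on the $i$th strip. The equations show that $\hat{\mathsf U}^\delta-\mathsf U^\delta\to0$ weakly, and the energy inequality gives $\int\eta_*(\hat{\mathsf U}^\delta)dr\le\int\eta_*(\mathsf U^\delta)dr$ for a.e. $t$. As $\eta_*$ is strictly convex, $\hat{\mathsf U}^\delta\to\mathsf U$ strongly. We can thus pass to the limit and obtain, with the initial data,
$$\pl_t\eta_\psi+\pl_rq_\psi\le-\rho u\int\{g\psi+(f+gcs)\psi'\}\,d\nu$$
for smooth convex $\psi$, and then for all convex $\psi$ by approximation. Multiplication by $a$ gives \eqref{ent}.

{\bf The expansion of $\ta$.}
From $(e^t\ta')'=\ka e^t\ta^{-\alpha-1}$ we get $0<\ta'\le\ka$. Also $\ta\to\infty$, since otherwise $\ta'$ would be bounded below by a positive constant. So $h=\ta^{1/\ka}$ satisfies $h'>0$ and $h'/h\to0$. A direct computation gives
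$$h''+h'=1+(1-\ka)h'^2/h .$$
Thus $h''=1-(1-o(1))h'$, which shows that $h'\to1$. Substituting this into the equation gives $h'=1+O(1/t)$ and $h=t+O(\ln t)$. A second substitution gives $h'=1+(1-\ka)/t+O(t^{-2}\ln t)$, and \eqref{h} follows.

\end{document}
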